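\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{RHp}{Riemann--Hilbert Problem}
\newtheorem*{assumptions}{Assumptions}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
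\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\jb}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title{Long-time, large-distance asymptotics of the dynamical\\
field correlation function of the Lieb--Liniger Bose gas\\
at finite coupling and finite temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the long-time, large-distance asymptotics of the field two-point function of the Lieb--Liniger Bose gas at finite coupling, in thermal and non-thermal equilibrium. Along a ray $x/t=\text{const}$ the function behaves like a complex power of $t$ times a decaying exponential. The rate and the power are given exactly by nonlinear integral equations with a complex saddle point. The result holds for every repulsive coupling and every temperature if the gas is sufficiently dilute, and for every temperature and every negative chemical potential if the coupling is sufficiently strong. We also prove that the thermodynamic limit of the correlation function is an absolutely convergent series of multiple integrals. The proof writes this series, up to negligible terms, as a Gaussian average of a Fredholm minor. We analyse the minor through a Riemann--Hilbert problem and the average by a saddle-point method in infinite dimensions.
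\end{abstract}

\tableofcontents

\section{Introduction}

The correlation function $\langle\Psi^\dagger(x,t)\Psi(0,0)\rangle$ of a Bose gas is the amplitude for removing a particle and putting it back at another point of space-time. At positive temperature it is expected to decay exponentially along every ray. The rate of decay is hard to obtain, even for integrable models. The form-factor series is oscillatory, and its exponentially small value results from cancellations among terms with a number of excitations proportional to $t$.

For the Lieb--Liniger gas \cite{LL} the problem has been solved at infinite coupling, where the spectrum is that of free Fermions. There the correlation function is a Fredholm minor of an integrable integral operator \cite{IIKS}, whose asymptotics was found by Its, Izergin, Korepin and Varzugin \cite{IIKV}. G\"ohmann, Kozlowski and Minin \cite{GKM} have recently analysed a more general kernel, with functional parameters, as a preparation for the case of finite coupling. With Wei{\ss}e they applied their analysis to the impenetrable gas \cite{GKMW}.

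At finite coupling the results on this problem have been formal or numerical. Kojima, Korepin and Slavnov \cite{KKS} expressed the correlation function as the vacuum expectation value of a Fredholm minor that depends on auxiliary quantum operators, the dual fields. Its and Slavnov \cite{IS} studied this minor with the dual fields treated as fixed functions. Slavnov \cite{S99} then averaged their asymptotic formula and arrived at integral equations related to the thermodynamic Bethe Ansatz. The prediction that equations of this kind govern the decay is his. The averaging changes the exponential rate, however, so its exchange with the long-time limit requires a proof. Related methods give the static thermal asymptotics \cite{KMS,PK} and the dynamical ground-state asymptotics \cite{K15}, subject to unproved assumptions. For the dynamical function at positive temperature there are also a low-density approximation \cite{Granet} and Monte Carlo computations \cite{SE}.

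In this work we prove the asymptotics at finite coupling, starting from the Hamiltonian on a circle. We treat the dilute gas at arbitrary coupling and the strongly coupled gas at arbitrary negative chemical potential. In both regimes the formulae for the rate and the power are exact in the coupling and in the density. To our knowledge this is the first proof of the long-time decay rate of this correlation function at positive temperature away from the free-Fermion point.

The results are stated in Section~\ref{sec:main}. In Section~\ref{sec:series} we sum the form-factor series in finite volume and bound the resulting multiple integrals by an electrostatic inequality. In Section~\ref{sec:minor} we analyse a Fredholm minor with complex functional parameters, along the lines of \cite{IS,GKM,IK}. In Section~\ref{sec:average} we realize the dual fields as complex Gaussian random functions. The bounds of Section~\ref{sec:series} allow us to discard the large fields, on which the minor is not under control, and the remaining average is evaluated at its saddle point. Section~\ref{sec:discussion} describes what remains open. The grand canonical ensemble is treated in an appendix.

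\section{Statement of the problem and main results}\label{sec:main}

\subsection{The correlation function}

We consider the Hamiltonian
\begin{equation}
H=\int_0^L\rd x\,\bigl(\partial_x\Psi^\dagger\partial_x\Psi+c\,\Psi^\dagger\Psi^\dagger\Psi\Psi\bigr),\qquad 0<c<\infty,
\end{equation}
with periodic boundary conditions, and put $\Psi(x,t)=\re^{\ri Ht}\Psi(x)\re^{-\ri Ht}$. Let
\begin{equation}
S(\lambda)=\frac{\lambda+\ri c}{\lambda-\ri c},\qquad
K(\lambda)=\frac{2c}{\lambda^2+c^2},\qquad
\fa_\mu(\lambda)=-\re^{-\ri L\lambda}\prod_{k=1}^N S(\lambda-\mu_k).
\end{equation}
A \emph{Bethe state} is labelled by a set $\mu$ of $N$ distinct real numbers with $\fa_\mu(\mu_k)=1$ for all $k$. It has energy $\sum\mu_k^2$ and momentum $\sum\mu_k$. The Bethe states form an orthogonal basis \cite{Dorlas}. We denote by $\cG_\mu(x,t)$ the expectation value of $\Psi^\dagger(x,t)\Psi(0,0)$ in the normalized state $\mu$.

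A sequence of Bethe states with $L\to\infty$ \emph{represents the filling fraction} $\vartheta$ if, for some $b_1>0$,
\begin{equation}\label{eq:represent}
\frac1L\sum_k\delta_{\mu_k}\to\rho(\lambda)\,\rd\lambda\ \text{ weakly},\qquad
\sup_L\frac1L\sum_k\re^{b_1\mu_k^2}<\infty,\qquad
\vartheta=\frac{2\pi\rho}{1+K*\rho}.
\end{equation}
The thermal filling fraction at temperature $T$ and chemical potential $h$ is \cite{YY}
\begin{equation}\label{eq:YY}
\vartheta=\frac1{1+\re^{\mathcal E/T}},\qquad
\mathcal E(\lambda)=\lambda^2-h-\frac{T}{2\pi}\bigl(K*\ln(1+\re^{-\mathcal E/T})\bigr)(\lambda).
\end{equation}
We first let $L\to\infty$. We then let $t\to+\infty$ with $x=2\lambda_0t$ and $\lambda_0\in\R$ fixed.

\subsection{Main notations and assumptions}

We write $\jb\lambda=(1+|\lambda|^2)^{1/2}$ and
\begin{equation}
U(\lambda)=\re^{\ri x\lambda-\ri t\lambda^2},\qquad q_\pm(\lambda)=\frac1\lambda-\frac1{\lambda\pm\ri c}.
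\end{equation}
A \emph{configuration} consists of $n$ real points $\mu_k$ of charge $-1$ and $n-1$ complex points $\lambda_j$ of charge $+1$. We denote all its points by $\xi_i$ and their charges by $s_i$, and we set
\begin{equation}\label{eq:WE}
W=\prod_{i<j}\Bigl(1+\frac{(\xi_i-\xi_j)^2}{c^2}\Bigr)^{-s_is_j},\qquad
E(\lambda)=\prod_iS(\lambda-\xi_i)^{-s_i}.
\end{equation}
For $\nu\in\{\pm\}^{n-1}$ let $Q_\nu$ be the $n\times n$ determinant whose $j$th row is $\bigl(q_{\nu_j}(\lambda_j-\mu_k)\bigr)_{k=1}^n$ for $j<n$ and whose last row consists of ones.

For $0<\eta\le c$ we introduce two contours, oriented from left to right,
\begin{equation}\label{eq:contours}
\cC_\pm=\Bigl\{y\pm\frac{\ri\eta}{8n\jb{y/\eta}}\Bigm| y\in\R\Bigr\},
\end{equation}
and on them the weights
\begin{equation}\label{eq:weights}
\begin{aligned}
w_{--}&=1,& w_{+-}=w_{-+}&=0,& w_{++}&=-E&&\text{on }\cC_+,\\
w_{--}&=-1-E^{-1},& w_{+-}=w_{-+}&=1,& w_{++}&=0&&\text{on }\cC_-.
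\end{aligned}
\end{equation}
The terms of our series, which do not depend on $\eta$, are
\begin{align}
\cI_n(\mu)&=\frac1{(n-1)!}\sum_{\nu,\nu'}\ \int\limits_{(\cC_+\cup\,\cC_-)^{n-1}}\prod_{j=1}^{n-1}\frac{\rd\lambda_j}{2\pi}\,w_{\nu_j\nu_j'}(\lambda_j)\;W\,Q_\nu Q_{\nu'}\prod_iU(\xi_i)^{s_i},\label{eq:In}\\
\cG_n(x,t)&=\frac1{n!}\int_{\R^n}\prod_{k=1}^n\frac{\rd\mu_k}{2\pi}\,\vartheta(\mu_k)\;\cI_n(\mu).\label{eq:Gn}
\end{align}
For the asymptotic analysis we need the following hypotheses.

\begin{assumptions}
\begin{enumerate}
\item[(1)] The function $\vartheta$ is non-negative on $\R$ and holomorphic in a strip $\Omega=\{|\Imag\lambda|<d\}$, where $|\vartheta(\lambda)|\le\varepsilon\,\re^{-b(\Real\lambda)^2}$ for some $b,\varepsilon>0$.
\item[(2)] One of the following holds.
\begin{enumerate}
\item[(A)] Dilute gas: $c>0$ is arbitrary, and $\varepsilon$ is below a positive threshold depending on $b,c,d,\lambda_0$.
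\item[(B)] Strong coupling: $\vartheta\le\bar\vartheta<1/2$ on $\R$, and $c$ is above a finite threshold depending on $b,d,\varepsilon,\bar\vartheta,\lambda_0$.
\end{enumerate}
\end{enumerate}
\end{assumptions}

\subsection{Main results}

\begin{theorem}\label{thm:series}
There is an absolute constant $\varepsilon_0>0$ with the following property. Let $\int_\R\vartheta(\lambda)\jb{\lambda/c}^7\rd\lambda\le\varepsilon_0c$. Then, for all $x,t\in\R$ and along every sequence that represents $\vartheta$, the function $\cG_\mu(x,t)$ converges to
\begin{equation}\label{eq:series}
\cG(x,t)=\frac1{\det_\R(1-K\vartheta/2\pi)}\sum_{n\ge1}\cG_n(x,t).
\end{equation}
The integrals and the series converge absolutely. If $\vartheta$ is given by \eqref{eq:YY}, the grand canonical expectation value of $\Psi^\dagger(x,t)\Psi(0,0)$ has the same limit.
\end{theorem}

The asymptotics of $\cG$ is described by a point $\Lambda$ and two holomorphic functions $E$ and $p$. With $\varsigma=\sgn\Real(\lambda-\Lambda)$ and the principal logarithm we define
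\begin{equation}\label{eq:L}
\cL(\lambda)=-\frac{\varsigma}{2\pi\ri}\ln\bigl[1+\vartheta(\lambda)(E^\varsigma(\lambda)-1)\bigr],\qquad
\vartheta_*(\lambda)=\frac{\vartheta(\lambda)E^\varsigma(\lambda)}{1+\vartheta(\lambda)(E^\varsigma(\lambda)-1)}.
\end{equation}
The equations for $\Lambda$, $E$ and $p$ are
\begin{subequations}\label{eq:system}
\begin{align}
E(\lambda)&=S(\lambda-\Lambda)\exp\Bigl\{-\ri\int_{\R+\Lambda}\rd\mu\,K(\lambda-\mu)\cL(\mu)\Bigr\},\label{eq:sysE}\\
p(\lambda)&=\lambda-\lambda_0+\int_{\R+\Lambda}\frac{\rd\mu}{2\pi}\,K(\lambda-\mu)\vartheta_*(\mu)p(\mu),\qquad p(\Lambda)=0.\label{eq:sysp}
\end{align}
\end{subequations}

\begin{theorem}\label{thm:main}
Let Assumptions (1) and (2) hold. On a sufficiently thin strip around $\R$, the system \eqref{eq:system} has exactly one solution for which $\Lambda-\lambda_0$, $\ln[E(\lambda)/S(\lambda-\Lambda)]$ and $p(\lambda)-\lambda+\lambda_0$ are uniformly small. For $x=2\lambda_0t$ and $t\to+\infty$,
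\begin{equation}\label{eq:main}
\cG(x,t)=t^{-(1-\tau)^2/2}\,\re^{t\Phi}\,\bigl(\mathcal A+\mathrm o(1)\bigr),
\end{equation}
where
\begin{equation}\label{eq:Phi}
t\Phi=\ri(t\Lambda^2-x\Lambda)+\ri\int_{\R+\Lambda}\rd\lambda\,(x-2t\lambda)\cL(\lambda),\qquad
\tau=\cL(\Lambda-0)-\cL(\Lambda+0).
\end{equation}
The constant $\mathcal A$ is given by \eqref{eq:amplitude}. It is non-zero if $\vartheta(\Lambda)\ne0$.
\end{theorem}

The proof shows that the three small quantities in the theorem are $\rO(\varepsilon)$ in case (A) and $\rO(1/c)$ in case (B). Hence, in the respective cases,
\begin{subequations}\label{eq:expansions}
\begin{align}
\Phi&=-\ri\lambda_0^2+\frac{2\ri c}{\pi}\int_\R\rd\lambda\,\frac{|\lambda-\lambda_0|\,\vartheta(\lambda)}{|\lambda-\lambda_0|-\ri c}+\rO(\varepsilon^2),\\
\Phi&=-\ri\lambda_0^2+\frac1\pi\int_\R\rd\lambda\,|\lambda-\lambda_0|\ln\bigl(1-2\vartheta(\lambda)\bigr)+\rO(1/c).
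\end{align}
\end{subequations}

\begin{corollary}
Let $T>0$ and $\lambda_0\in\R$. Suppose that either $c>0$ is arbitrary and $h\le h_0(c,T,\lambda_0)$, or $h<0$ is arbitrary and $c\ge c_0(h,T,\lambda_0)$. Then the thermodynamic limit of the grand canonical correlation function exists and satisfies \eqref{eq:main} with $\mathcal A\neq0$ and $\Real\Phi<0$.
\end{corollary}

\begin{proof}
The pressure $P=\frac T{2\pi}\int\ln(1+\re^{-\mathcal E/T})$, see \cite{YY,DLP}, is at most that of the ideal Bose gas. For $|\Imag\lambda|\le c/2$ the last term in \eqref{eq:YY} is $\rO(P/c)$, which tends to zero as $h\to-\infty$ or $c\to\infty$. So $\vartheta$ has no zeros in a fixed strip and satisfies the Assumptions, with $\varepsilon=\rO(\re^{h/T})$ in the first case. The sign of $\Real\Phi$ follows from \eqref{eq:expansions}.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item The ray $\lambda_0=0$, which gives the autocorrelation function, is included.
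\item For $c=\infty$ the system gives $E=-1$, $\Lambda=\lambda_0$ and $\tau=\ln(1-2\vartheta(\lambda_0))/\pi\ri$. This agrees with the rate and the power known for the impenetrable gas \cite{IIKV}.
\item The condition $p(\Lambda)=0$ says that a hole of rapidity $\Lambda$ has effective velocity $x/t$ in a background with the complex filling fraction $\vartheta_*$.
\item For $x=t=0$ a residue calculation gives $\cI_1=1$ and $\cI_2=2K(\mu_1-\mu_2)-2K(0)$. With these values \eqref{eq:series} reproduces the density $\int\rho$ to second order in $\vartheta$, as it must.
\end{enumerate}
\end{remarks}

\section{The form-factor series}\label{sec:series}

In this section we prove Theorem~\ref{thm:series}. The letter $C$ denotes absolute constants.

\subsection{Bounds on the multiple integrals}

The factor $W$ can be larger than $\re^{n^2}$. We first show that the determinants compensate for this.

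\begin{lemma}\label{lem:point}
Let $c=1$ and $|\Imag\lambda_j|\le1/8n$ for all $j$. Let $r_i$ be the smaller of $1/8n$ and half the distance from $\xi_i$ to the nearest point of opposite charge. Then
\begin{equation}
|W|^{1/2}|Q_\nu|\le C^n\prod_k\jb{\mu_k}^3\prod_j\jb{\lambda_j}^{-1}\prod_ir_i^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $y_j=\lambda_j$ if $\nu_j=+$ and $y_j=\lambda_j-\ri$ otherwise. Since $q_-(\lambda)=-q_+(\lambda-\ri)$, row $j$ of $Q_\nu$ is $\pm q_+(y_j-\mu_k)$. We multiply it by $(y_j-\ri)^2$, which has modulus at least $\jb{\lambda_j}^2/C$, and use
\begin{equation}
(y-\ri)^2q_+(y-\mu)=\ri+\frac{(\mu-\ri)^2}{y-\mu}-\frac{(\mu-2\ri)^2}{y-(\mu-\ri)}.
\end{equation}
The constant $\ri$ is removed by means of the last row. We expand along that row, which deletes one point $\mu_l$, and then expand by linearity in the columns. This gives $n2^{n-1}$ Cauchy determinants with coefficients bounded by $C^n\prod\jb{\mu_k}^2$.

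In each of them the remaining points fall into two groups, those shifted by $-\ri$ and those not shifted. The modulus of the Cauchy determinant is a product over pairs. A pair within one group contributes $|\xi_i-\xi_j|^{s_is_j}$, and any other pair contributes $|\xi_i-\xi_j\pm\ri|^{s_is_j}$. The numbers
\[
|1+(\xi_i-\xi_j)^2|^{1/2},\qquad|\xi_i-\xi_j\pm\ri|,\qquad|\xi_i-\bar\xi_j-\ri|
\]
agree up to factors $\re^{C/n}$, so we may exchange them at a total cost $C^n$. After multiplication by $|W|^{1/2}$ the pairs from different groups therefore cancel. The pairs in $|W|^{1/2}$ that contain $\mu_l$ give at most $C^n\prod\jb{\lambda_j}\prod\jb{\mu_k}$, because $\jb{\lambda_j-\mu_l}\le2\jb{\lambda_j}\jb{\mu_k}\jb{\mu_k-\mu_l}$.

Each group leaves a factor $\exp\{-\sum_{i<j}s_is_j\,g(\xi_i,\xi_j)\}$, where $g(z,z')=\ln|(z-\bar z'-\ri)/(z-z')|$ is the Green function of the half-plane $\Imag z<1/2$. We bound it by Onsager's argument \cite{Onsager}. Spread each charge uniformly over the circle of radius $r_i$ around $\xi_i$. This leaves the interaction of opposite charges unchanged, since their discs do not overlap. It does not increase the interaction of equal charges, since $g$ is superharmonic. The Green energy of the spread charges is non-negative, whence
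\begin{equation}
-\sum_{i<j}s_is_j\,g(\xi_i,\xi_j)\le\frac12\sum_i\ln\frac{|\xi_i-\bar\xi_i-\ri|}{r_i}\le\frac12\sum_i\ln\frac2{r_i}.
\end{equation}
Collecting the factors proves the lemma.
\end{proof}

\begin{lemma}\label{lem:int}
On the contours \eqref{eq:contours} we have $|E^{\pm1}(\lambda_j)|\le C$ and
\begin{equation}\label{eq:int}
\sum_{\nu,\nu'}\int|WQ_\nu Q_{\nu'}|\prod_j\jb{\lambda_j/c}^{1/2}|\rd\lambda_j|
\le c\,n!\,(n-1)!\Bigl(\frac{C\ln(\re c/\eta)}{\eta}\Bigr)^n\prod_k\jb{\mu_k/\eta}^7.
\end{equation}
For $\Imag t\le0$ we also have $\prod_j|U(\lambda_j)|\le\re^{C(\eta|x|+\eta^2|t|)}$. With $\eta=c$ the same bounds hold on the lines $\R\pm\ri c/8n$, the last one for $t\in-\ri\R_+$.
\end{lemma}

\begin{proof}
By scaling we may take $c=1$. Each of the $2n-1$ factors of $E(\lambda_j)$ has modulus $\re^{\rO(1/n)}$, and the bound on $U$ is immediate. We apply Lemma~\ref{lem:point} to both determinants. The radius at $\mu_k$ satisfies $r^{-1}\le Cn\jb{\mu_k/\eta}/\eta$. The radius at a point $\lambda$ of the contour satisfies
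\[
r^{-1}\le8n+\sum_k\frac{2}{|\lambda-\mu_k|}\,\mathbf 1_{|\lambda-\mu_k|<1/4n}.
\]
The integral of the $k$th term against $\jb\lambda^{-3/2}|\rd\lambda|$ is at most $C\jb{\mu_k}^{-3/2}\ln(\re\jb{\mu_k/\eta}/\eta)\le C\ln(\re/\eta)$. So each $\lambda_j$-integration gives at most $Cn\ln(\re/\eta)$. Finally, $n^{2n-1}\le C^nn!\,(n-1)!$.
\end{proof}

\subsection{Summation over the intermediate states}

Let $t=-\ri\beta$ with $\beta>0$, and let $\mu$ be a Bethe state with $N$ roots. We put
\[
R(\lambda,\mu_k)=q_-(\lambda-\mu_k)-\fa_\mu(\lambda)q_+(\lambda-\mu_k),\qquad
L_k=L+\sum_lK(\mu_k-\mu_l),
\]
and $\cN_\mu=\det[L_k\delta_{kl}-K(\mu_k-\mu_l)]$. The function $R$ is regular at $\lambda=\mu_k$, and $\fa_\mu'(\mu_k)=-\ri L_k$. On the simplex $0<x_1<\dots<x_N<L$ the wave function is
\[
\phi_\mu=\sum_{\pi\in\mathfrak S_N}\prod_{j<k}\Bigl(1+\frac{\ri c}{\mu_{\pi j}-\mu_{\pi k}}\Bigr)\,\re^{\ri\sum_j\mu_{\pi j}x_j}.
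\]
For arbitrary $\lambda\in\mathbb C^N$, Slavnov's formula \cite{S89} and its limiting case, the Gaudin--Korepin formula \cite{K82}, read
\begin{equation}
\int\phi_{-\lambda}\phi_\mu=\frac{\prod_{j,k}(\lambda_j-\mu_k-\ri c)\,\det[R(\lambda_j,\mu_k)]}{c^N\prod_{j<k}(\lambda_j-\lambda_k)(\mu_k-\mu_j)},\qquad
\int|\phi_\mu|^2=\cN_\mu\prod_{j<k}\Bigl(1+\frac{c^2}{(\mu_j-\mu_k)^2}\Bigr).
\end{equation}
Multiply the first formula by $\ri\lambda_N$ and let $\lambda_N\to-\ri\infty$. The left-hand side becomes the matrix element of $\Psi(0)$, and the last row of the determinant becomes a multiple of a row of ones. We denote the determinant with this row by $\det[R;1]$. For real $\lambda$ we have $\bar R=-R/\fa_\mu$. Inserting the Bethe states $\lambda$ with $N-1$ roots, we thus obtain
\begin{equation}\label{eq:ff}
\cG_\mu=\frac1{\cN_\mu}\sum_\lambda\frac{f(\lambda)}{\cN_\lambda},\qquad
f(\lambda)=W\det[R;1]^2\prod_j\frac{-1}{\fa_\mu(\lambda_j)}\prod_iU(\xi_i)^{s_i}.
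\end{equation}

The function $f$ is symmetric and holomorphic for $|\Imag\lambda_j|<c/2$. It has Gaussian decay and vanishes when two arguments coincide. The map $\lambda\mapsto(\ri\ln\fa_\lambda(\lambda_j))_j$ is a diffeomorphism of $\R^{N-1}$ with Jacobian $\cN_\lambda$ \cite{YY}. Poisson summation, used as in \cite{KKS}, gives
\[
\sum_\lambda\frac{f(\lambda)}{\cN_\lambda}=\frac1{(N-1)!}\sum_{m\in\mathbb Z^{N-1}}\int_{\R^{N-1}}f(\lambda)\prod_j\fa_\lambda(\lambda_j)^{m_j}\frac{\rd\lambda_j}{2\pi}.
\]
Fix $0<y\le c/8$. We move $\lambda_j$ to $\R-\ri y$ if $m_j\ge0$ and to $\R+\ri y$ otherwise. Note that $|S|\ge1$ in the upper half-plane and $|S|\le1$ in the lower one. Therefore
\begin{equation}\label{eq:abig}
|\fa_\lambda(\lambda_j)|^{\pm1}\ge\re^{Ly}\quad\text{if }\Imag\lambda_j=\pm y\text{ and }|\Imag\lambda_i|\le y\text{ for all }i.
\end{equation}
The geometric series converge and produce the factors $\iota_j=1/(1-\fa_\lambda(\lambda_j))$. Each $\lambda_j$ now runs around the strip $|\Imag\lambda|<y$ in the positive direction.

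We expand the two determinants in $f$. Consider a term in which row $j$ meets column $k$ of the first and column $l$ of the second determinant. Abbreviate $q_\pm=q_\pm(\lambda_j-\mu_k)$ and $\tilde q_\pm=q_\pm(\lambda_j-\mu_l)$. Since $\fa_\mu=E\,\fa_\lambda$, we have at $\lambda_j$
\begin{multline}\label{eq:split}
-\frac{\iota_j}{\fa_\mu}R(\lambda_j,\mu_k)R(\lambda_j,\mu_l)=\Bigl(1-\frac1{\fa_\mu}\Bigr)q_-\tilde q_-\\
+\Bigl[-\Bigl(1+\frac{\iota_j}{E}\Bigr)q_-\tilde q_-+\iota_j(q_-\tilde q_++q_+\tilde q_-)+E(1-\iota_j)q_+\tilde q_+\Bigr].
\end{multline}
By \eqref{eq:abig} all other factors of the integrand are holomorphic in $\lambda_j$ in the strip. The first term on the right has a pole only if $k=l$. Its integral sets $\lambda_j=\mu_k$ and gives a factor $L_k$. The pair $(\lambda_j,\mu_k)$ then drops out of $W$, $E$ and $\prod U^{s_i}$, and both determinants reduce to minors with the same sign. A given set of $N-n$ roots can be removed in this manner in $(N-1)!/(n-1)!$ ways. We arrive at the exact formula
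\begin{equation}\label{eq:finite}
\cG_\mu=\frac{\prod_kL_k}{\cN_\mu}\sum_{n=1}^N\ \sum_{\substack{A\subset\{1,\dots,N\}\\|A|=n}}\frac{\cI_n^L(\mu_A)}{\prod_{k\in A}L_k}.
\end{equation}
Here $\cI_n^L$ is the integral \eqref{eq:In} over the lines $\R\mp\ri y$, with weights equal to $\pm$ the coefficients in the square bracket of \eqref{eq:split}. By \eqref{eq:abig} we may change the common height of these lines to $y=c/8n$ in the $n$th term.

\subsection{The thermodynamic limit}

From \eqref{eq:represent} and $K\le2/c$ we get $2\pi\|\rho\|_1\le\|\vartheta\|_1(1+2\|\rho\|_1/c)$. For small $\varepsilon_0$ this gives $K*\rho\le1$ and $\rho\le\vartheta/\pi$, and $N\le cL$ for large $L$. By \eqref{eq:abig} the $\iota_j$ are then bounded by an absolute constant. For fixed $n$ they tend uniformly to $1$ on the lower line and to $0$ on the upper line, so the weights tend to \eqref{eq:weights}.

By Lemma~\ref{lem:int} the $n$th term of the sum in \eqref{eq:finite} is bounded by
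\[
c\,\re^{C(c|x|+c^2\beta)}\Bigl(\frac C{cL}\sum_k\jb{\mu_k/c}^7\re^{\beta\mu_k^2}\Bigr)^n.
\]
For $\beta\le\beta_0$, with $\beta_0>0$ small, and for large $L$, the bracket is at most $C\varepsilon_0\le1/2$. We may thus take the limit term by term. The measures $\sum_k\delta_{\mu_k}/L_k$ converge to $\vartheta\,\rd\lambda/2\pi$, with uniformly integrable tails by \eqref{eq:represent}. Hence the $n$th term tends to $\cG_n$. Likewise the Fredholm expansion and Hadamard's inequality give $\cN_\mu/\prod L_k\to\det(1-K\vartheta/2\pi)$, which is close to $1$. This proves \eqref{eq:series} for $t=-\ri\beta$ with $0<\beta\le\beta_0$.

To reach real times we write $\cG_\mu(x,t)=\int\re^{-\ri te}\,m_x(\rd e)$, where $e$ is the energy of the intermediate state minus that of $\mu$. We have $|m_x|\le m_0$, and $m_0$ has mass $N/L$. Moreover $\int e\,m_0(\rd e)\le0$. This follows from translation invariance and the form inequality $\int\Psi^\dagger(x)H\Psi(x)\rd x\le NH$, whose left-hand side is $N-1$ times the kinetic energy plus $N-2$ times the interaction energy. Since $\int\re^{-\beta_0e}m_0(\rd e)$ is bounded in $L$, so is $\int|e|\,\re^{-\beta e}m_0(\rd e)$ for $0\le\beta\le\beta_0/2$.

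The functions $\cG_\mu(x,\cdot)$ are therefore bounded and equicontinuous on the closed strip $-\beta_0/2\le\Imag t\le0$ and holomorphic inside. By Lemma~\ref{lem:int} the right-hand side of \eqref{eq:series} is continuous on this strip and holomorphic inside. All limit points agree with it on the imaginary axis, hence everywhere. Together with Appendix~\ref{app:gibbs} this proves Theorem~\ref{thm:series}.

\section{Asymptotic analysis of a Fredholm minor}\label{sec:minor}

A shift of all rapidities in \eqref{eq:series} shows that $\cG(2\lambda_0t,t)$ equals $\re^{-\ri\lambda_0^2t}$ times the function $\cG(0,t)$ of the filling fraction $\vartheta(\cdot+\lambda_0)$. We therefore set $\lambda_0=0$. In case (A) we also rescale to $c=1$. Thus $c\ge1$ from now on. We call $\varepsilon$ in case (A), and $1/c$ in case (B), the \emph{small parameter}. Constants $C$ may depend on the other data in the Assumptions, but not on the small parameter, on $t$ or on $n$. We are free to decrease $d$, and we take $d\le1/16$.

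\subsection{The functional parameters}

Let $X$ be the Banach space of functions $v$, continuous on $\bar\Omega$ and holomorphic in $\Omega$, with $v(0)=0$ and $v=\mathrm o(\jb\lambda)$ at infinity. Let $Y$ be the Hilbert space of functions $\sigma$ on $\R$ with finite norm. The two norms are
\begin{equation}
\|v\|=\sup_\Omega\frac{|v(\lambda)|}{\jb\lambda},\qquad
\|\sigma\|^2=\int_\R\frac{\rd k}{|k|}\,\frac{\re^{-c|k|/2}}{|ck|^{1/4}}\,|\sigma(k)|^2.
\end{equation}
For $|\Imag\lambda|\le c/8$ we define $\mathsf e(\lambda)\in Y$ by $\mathsf e(\lambda)(k)=\re^{\ri k\lambda}-1$, and we put
\begin{equation}
\varphi_\sigma(\lambda)=\int_\R\frac{\rd k}{k}\,\re^{-c|k|-\ri k\lambda}\sigma(k),\qquad
Z(\sigma)=\int_\R\frac{\rd k}{|k|}\,\re^{-c|k|}\Bigl(\frac12\sigma(k)\sigma(-k)-\sigma(k)\Bigr)
\end{equation}
and $E_\sigma=S\,\re^{-\varphi_\sigma}$. Direct estimates give
\begin{equation}
\|\mathsf e(\lambda)\|\le C|\lambda/c|^{1/8},\qquad|\varphi_\sigma(\lambda)|\le C\|\sigma\|,\qquad|Z(\sigma)|\le C(1+\|\sigma\|)^2.
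\end{equation}
Furthermore,
\begin{equation}\label{eq:fourier}
\varphi_{\mathsf e(\xi)}(\lambda)=\ri\int_0^\xi K(\lambda-y)\,\rd y=\ln\frac{S(\lambda-\xi)}{S(\lambda)},\qquad
\int_\R\frac{\rd k}{|k|}\,\re^{-c|k|}(1-\re^{\ri k\xi})=\ln\Bigl(1+\frac{\xi^2}{c^2}\Bigr).
\end{equation}
Since $\sum s_i=-1$, the quantities \eqref{eq:WE} of a configuration are therefore
\begin{equation}\label{eq:collective}
W=\re^{Z(\sigma_\xi)},\qquad E=E_{\sigma_\xi},\qquad\text{where }\sigma_\xi=\sum_is_i\,\mathsf e(\xi_i).
\end{equation}

We now treat $\sigma$ as an independent parameter. Let $r_0>0$ be small and $\|v\|\le r_0$. For the rest of this section,
\begin{equation}
u(\lambda)=-\ri\lambda^2+v(\lambda),\qquad U=\re^{tu},\qquad E=E_\sigma.
\end{equation}
We define $B_n(v,\sigma)$ by \eqref{eq:In}, \eqref{eq:Gn} with these $U$ and $E$ and with $W$ omitted. The contours $\cC_\pm$ are replaced by \emph{bent contours}. These follow $\R\pm\ri d/2$ for $|\Real\lambda|<\max|\mu_k|+1$ and follow $\Imag\lambda=-\frac d2\sgn\Real\lambda$ outside this range, with vertical connecting segments. On their tails $U$ decays exponentially. Since $\vartheta$ has Gaussian decay, the integrals converge absolutely and $B_n$ is holomorphic in $(v,\sigma)$. By the Andr\'eief identity
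\begin{align}
B_n&=\frac1{n!}\int_{\R^n}\prod_k\frac{\rd\mu_k}{2\pi}\,\frac{\vartheta(\mu_k)}{U(\mu_k)}\;\partial_a\det\bigl[\cK(\mu_k,\mu_l)+a\bigr],\label{eq:Bn}\\
\cK(\mu,\mu')&=\sum_{\nu,\nu'=\pm}\int_{\cC_+\cup\,\cC_-}\frac{\rd\lambda}{2\pi}\,U(\lambda)w_{\nu\nu'}(\lambda)\,q_\nu(\lambda-\mu)q_{\nu'}(\lambda-\mu').
\end{align}
Thus $B=\sum_{n\ge1}B_n$ is a Fredholm minor.

We put $g_\pm=E^{\pm1}-1$, $D_\pm=1+\vartheta g_\pm$ and $\tau(\lambda)=(\ln D_++\ln D_-)/2\pi\ri$. If $d$, $r_0$ and the small parameter are small enough, then for $\|\sigma\|\le r_0$
\begin{equation}\label{eq:small}
\sup_\Omega|\vartheta|\cdot\sup_\Omega|g_\pm|\le\text{const}<1,\qquad\sup_\Omega|\Real\tau(\lambda)|\le\frac1{12}.
\end{equation}
This is clear in case (A). In case (B) it follows by uniform continuity, because $|g_\pm|\le2$ and $D_-=\bar D_+$ for real $\lambda$ and $\sigma=0$.

The function $u'$ has a simple zero $\Lambda=\rO(\|v\|)$, and $u(\Lambda)=\rO(\|v\|^2)$. With $\cL$ defined by \eqref{eq:L} we set
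\begin{equation}\label{eq:action}
\cS(v,\sigma)=-u(\Lambda)+\int_{\R+\Lambda}\rd\lambda\,u'(\lambda)\cL(\lambda).
\end{equation}
This function is holomorphic for $\|v\|,\|\sigma\|<r_0$, and $|\cS|\le C(\|v\|^2+\varepsilon)$ there.

\begin{proposition}\label{prop:minor}
Let $r_0$ and the small parameter be small enough, let $\|v\|<r_0$, and let $t$ be large.
\begin{enumerate}
\item[(i)] For all $\sigma\in Y$ we have $|B_n|\le2\,\re^{Ct\|v\|^2}\bigl(C\varepsilon t\,\re^{C\|\sigma\|}\bigr)^n/n!$.
\item[(ii)] For $\|\sigma\|<r_0$ we have $B=\re^{t\cS}\,t^{-(1-\tau(\Lambda))^2/2}\,\mathcal B_t$. The holomorphic functions $\mathcal B_t$ are bounded uniformly in $t,v,\sigma$. As $t\to\infty$ they converge pointwise to a function $\mathcal B$, which is non-zero where $\vartheta(\Lambda)\ne0$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section.

\subsection{Operator form of the minor}

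Define $\omega$ by $u=u(\Lambda)-\ri\omega^2$. Then
\[
\omega(\lambda)=(\lambda-\Lambda)\Bigl(1+\ri\,\frac{v(\lambda)-v(\Lambda)-v'(\Lambda)(\lambda-\Lambda)}{(\lambda-\Lambda)^2}\Bigr)^{1/2},
\]
so $\omega=\lambda+\rO(r_0)$ and $\omega'=1+\rO(r_0)$ for $|\Imag\lambda|\le3d/4$. We move the $\mu_k$ in \eqref{eq:Bn} to the curve $\Gamma=\omega^{-1}(\R)$, which passes through $\Lambda$. Since $B_n$ is homogeneous of degree $-1$ in $U$, we may extract a factor $\re^{-tu(\Lambda)}$ and take $U=\re^{-\ri t\omega^2}$, which is unimodular on $\Gamma$.

On $L^2(\Gamma)$ we use the bilinear pairing $(f,\tilde f)=\int f\tilde f\,\rd\mu/2\pi\ri$. Transposes and tensor products refer to this pairing, and $f_z(\mu)=1/(\mu-z)$. Let $C_\pm f$ be the boundary values of $(f_z,f)$ from above and below, and let $P_\pm=\pm C_\pm$. Then $P_\pm^\intercal=P_\mp$. We need two properties of these projections.

First, in the variable $\omega$ they differ in norm by $\rO(r_0)$ from the orthogonal Hardy projections, by Calder\'on's theorem \cite{Calderon}. Second, $U^{-1}P_\pm U$ and $UP_\pm U^{-1}$ converge strongly as $t\to\infty$. Indeed, let $f$ be smooth with compact support in one half of $\Gamma\setminus\{\Lambda\}$. The Fourier transform of $U^{\pm1}f$ in $\omega$ escapes to $+\infty$ or to $-\infty$. On functions with this support, $P_\pm$ differs from the Hardy projection by a Hilbert--Schmidt operator. So the limit is $f$ or $0$, and such $f$ span a dense subspace.

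Let $\vartheta_2=\re^{-b\lambda^2/2}$ and $\vartheta_1=\vartheta/\vartheta_2$. Let $V=\vartheta_1U^{-1}\cK\vartheta_2$, where $\cK$ acts with the measure $\rd\mu'/2\pi$. In $\cK$ we take $\cC_\pm=\omega^{-1}\{y\pm\ri/(t\jb y)\}$, on which $U$ is bounded, and we split each $q_\pm$ into its two terms. The terms without a shift by $\pm\ri c$ add up to
\begin{equation}\label{eq:K0}
\cK_0=\sum_\pm\int_{\cC_\pm}\frac{\rd\lambda}{2\pi\ri}\,Ug_\pm\,f_\lambda\otimes f_\lambda=P_-Ug_+P_++P_+Ug_-P_-.
\end{equation}
The second form is obtained by letting the contours approach $\Gamma$.

For the other terms let $\mathfrak H=L^2(\Gamma+\ri c)\oplus L^2(\Gamma-\ri c)\oplus\mathbb C$. Define $Jf\in\mathfrak H$ by $(Jf)(z)=-(f_z,f)$ on the two curves and by $(Jf)_\infty=c^{-1/2}(1,f)$ in the last component. Let $J_1=\vartheta_1U^{-1}J^\intercal$ and $J_2=J\vartheta_2$. Then
\begin{equation}\label{eq:V}
V=V_0+J_1A+A'J_2+J_1A''J_2,\qquad V_0=\vartheta_1U^{-1}\cK_0\vartheta_2.
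\end{equation}
The blocks of $A$, $A'$ and $A''$ are sums of operators $\pm wUP\vartheta_2$, $\pm\vartheta_1U^{-1}PUw$ and $\pm wU$, respectively, where $w$ is one of the weights \eqref{eq:weights} and $P\in\{P_+,P_-\}$. The blocks involving the summand $\mathbb C$ are zero.

For $z\in\Gamma\pm\ri c$ we have
\[
\frac1{z-\mu}=\frac1z\mp\frac{\ri\mu}{z}\int_0^\infty\re^{\pm\ri k(z-\mu)}\,\rd k.
\]
This writes $J_1$ and $J_2$ as integrals of rank-one operators and gives the trace-norm bounds $\|J_1\|_1\le C\varepsilon c^{-1/2}$ and $\|J_2\|_1\le Cc^{-1/2}$. On $\cC_\pm$ we have $\|\vartheta_2f_\lambda\|^2\le C(t\jb y\re^{-by^2/2}+\jb y^{-2})$, and $|\vartheta_1|\le C\varepsilon|\vartheta_2|$. The first form of \eqref{eq:K0} and \eqref{eq:V} then give $\|V\|_1\le C\varepsilon t\,\re^{C\|\sigma\|}$. Now $\re^{tu(\Lambda)}B_n$ is the difference of the $n$th terms of two Fredholm series: that of $V$ plus a rank-one operator of norm $\rO(\varepsilon)$, and that of $V$. This proves part (i).

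From now on $\|\sigma\|<r_0$. By the first property of $P_\pm$ we have $\|\cK_0\|\le(1+\rO(r_0))\max_\pm\sup|g_\pm|$. By \eqref{eq:small} the Neumann series of $(1+V_0)^{-1}$ converges uniformly in $t$. By the second property, $(1+V_0)^{-1}$, $(1+UV_0U^{-1})^{-1}$ and their transposes converge strongly.

\subsection{The Riemann--Hilbert problem and its relation to the determinant}

The operator $V_0$ is integrable in the sense of \cite{IIKS}. We put $m=\vartheta/U$ and use the Pauli matrices $\sigma^z,\sigma^\pm$.

\begin{RHp}
Find a bounded unimodular matrix $\chi$, holomorphic off $\Gamma$ and tending to $1$ as $\lambda\to\pm\ri\infty$, such that $\chi_+=\chi_-G_\chi$ on $\Gamma$, where
\begin{equation}\label{eq:jump}
G_\chi=(1+Ug_-\sigma^+)(1+m\sigma^-)(1+Ug_+\sigma^+).
\end{equation}
\end{RHp}

We construct a solution for large $t$ in the next subsection. The following identities are standard (compare \cite[Section~3]{GKM}). We derive them in the form we need.

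\begin{lemma}\label{lem:RH}
Let $\cR=(1+m\cK_0)^{-1}m$ and $\Theta=\chi^{-1}\chi'$. For $z,z'\notin\Gamma$,
\begin{equation}\label{eq:green}
(f_z,\cR f_{z'})=\frac{\chi_{21}(z)\chi_{11}(z')-\chi_{11}(z)\chi_{21}(z')}{z-z'}.
\end{equation}
If $\psi$ is holomorphic near $\Gamma$ with Gaussian decay, then under the variation $\delta U=\psi U$
\begin{equation}\label{eq:var}
\delta\ln\det(1+V_0)=\oint\frac{\rd\lambda}{2\pi\ri}\,\psi\,\Theta_{11},
\end{equation}
where the contour surrounds $\Gamma$ in the positive direction.
\end{lemma}

\begin{proof}
Let $\mathsf h=C_-(Ug_+)+C_+(Ug_-)$. By partial fractions in \eqref{eq:K0}, $[\mu,\cK_0]=\mathsf h\otimes1-1\otimes\mathsf h$, that is, $\cK_0=C_+\mathsf h-\mathsf hC_+$. Let $\chi^{(1)},\chi^{(2)}$ be the columns of $\chi$. The jump condition says that
\[
F:=\chi_+^{(2)}-Ug_+\chi_+^{(1)}=\chi_-^{(2)}+Ug_-\chi_-^{(1)},\qquad\chi_+^{(1)}-\chi_-^{(1)}=mF.
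\]
The Cauchy transform $\hat{\mathsf h}$ of $U(g_++g_-)$ is bounded, as one sees by bending the contour. Its boundary values are $\mathsf h\pm Ug_\pm$, so those of $\chi^{(2)}-\hat{\mathsf h}\chi^{(1)}$ are $F-\mathsf h\chi_\pm^{(1)}$. By Liouville's theorem
\[
\chi^{(1)}(z)=\tbinom10+(f_z,mF),\qquad F-\mathsf h\chi_+^{(1)}=\tbinom01-C_+(\mathsf hmF).
\]
Hence $(1+\cK_0m)F=\binom{\mathsf h}{1}$, which gives $\chi_{11}(z)=1+(f_z,\cR\mathsf h)$ and $\chi_{21}(z)=(f_z,\cR1)$. Evaluating $[\mu,\cR]=-\cR[\mu,\cK_0]\cR$ between $f_z$ and $f_{z'}$ yields \eqref{eq:green}. In particular $(f_z,\cR f_z)=\Theta_{21}(z)$.

In the same way, the commutator of $\mu$ with $(1+\cK_0m)^{-1}\cK_0$ is $F_1\otimes F_2-F_2\otimes F_1$. Varying $m$ and the first form of \eqref{eq:K0}, we find
\[
\delta\ln\det(1+V_0)=\int_\Gamma\frac{\rd\lambda}{2\pi\ri}\,\psi\,\bigl[Ug_-\Theta_{21,-}-m(F_1'F_2-F_2'F_1)+Ug_+\Theta_{21,+}\bigr].
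\]
The three terms in the bracket are minus the changes of $\Theta_{11}$ under the three factors in \eqref{eq:jump}. So the bracket equals $\Theta_{11,-}-\Theta_{11,+}$.
\end{proof}

\subsection{Transforming the Riemann--Hilbert problem}

We apply the nonlinear steepest descent method \cite{DZ}, with the variable-parameter parametrix of \cite{IS,GKM}. Let $\gamma=g_++g_-+\vartheta g_+g_-$. Then $G_\chi=G^-\re^{2\pi\ri\cL\sigma^z}G^+$, where
\begin{equation}
\begin{aligned}
G^-&=1+\frac m{D_-}\sigma^-,&G^+&=1+\frac{U\gamma}{D_-}\sigma^+&&\text{to the left of }\Lambda,\\
G^-&=1+\frac{U\gamma}{D_+}\sigma^+,&G^+&=1+\frac m{D_+}\sigma^-&&\text{to the right of }\Lambda.
\end{aligned}
\end{equation}
We draw four \emph{legs}. In the $\omega$-plane they leave $0$ along the diagonals and continue horizontally at $|\Imag\omega|=d/4$. With
\[
\alpha(z)=\exp\int_\Gamma\frac{\cL(\lambda)\,\rd\lambda}{\lambda-z}
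\]
we set $\Upsilon=\chi(G^+)^{-1}\alpha^{-\sigma^z}$ between $\Gamma$ and the upper legs, $\Upsilon=\chi G^-\alpha^{-\sigma^z}$ between $\Gamma$ and the lower legs, and $\Upsilon=\chi\alpha^{-\sigma^z}$ elsewhere. Then $\Upsilon$ jumps only across the legs, by $\alpha^{\sigma^z}G^\pm\alpha^{-\sigma^z}$. Outside the disc $\mathcal U=\{|\omega|<d/8\}$ these jumps are $1+\rO(\re^{-t\jb\lambda/C})$.

Consider the same transformed problem with $\Gamma=\R$, $U=\re^{-\ri\zeta^2}$, straight legs and constant $\vartheta,g_\pm$. Here $\alpha$ is replaced by $\alpha_0=\zeta^{\cL_\ell}(-\zeta)^{-\cL_r}$, where $\cL_\ell,\cL_r$ are the left and right values of $\cL$. This model problem is solved by parabolic cylinder functions \cite{Its}; see \cite[Sections 4.5 and 5.1]{GKM}, whose $\tau$ has the opposite sign. Its solution $\Upsilon_0$ is holomorphic in the constants, and the corresponding $\chi$ is bounded at $\zeta=0$. At infinity
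\begin{equation}\label{eq:model}
\Upsilon_0=1+\frac{\Upsilon_1}\zeta+\frac{\Upsilon_2}{\zeta^2}+\rO(\zeta^{-3}),\qquad
(\Upsilon_1^2)_{11}=-\frac{\ri\tau}2,\qquad(\Upsilon_2)_{11}=\frac{\ri\tau(\tau-1)}4.
\end{equation}
Here $\Upsilon_1$ is off-diagonal and $\Upsilon_2$ is diagonal. The entry $(\Upsilon_1)_{21}$ is $\vartheta$ times a product of exponentials and of the Gamma function at $1-\tau$, so it vanishes only if $\vartheta=0$.

We insert $\zeta=\sqrt t\,\omega(\lambda)$ and the functions $\vartheta(\lambda)$, $g_\pm(\lambda)$. The ratio $\varkappa=\alpha/\alpha_0$ has no jump near $\mathcal U$ and a removable singularity at $\Lambda$. It equals $t^{-\tau(\lambda)/2}$ times a zero-free function independent of $t$. The parametrix $\cP=\varkappa^{\sigma^z}\Upsilon_0\varkappa^{-\sigma^z}$ has exactly the jumps of $\Upsilon$ in $\mathcal U$. By \eqref{eq:small}, in a neighbourhood of $\partial\mathcal U$,
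\begin{equation}\label{eq:P}
\cP=1+\frac{\cP_1}{\sqrt t\,\omega}+\frac{\Upsilon_2}{t\omega^2}+\rO(t^{-17/12}),\qquad
\cP_1=\varkappa^{\sigma^z}\Upsilon_1\varkappa^{-\sigma^z}=\rO(t^{1/12}).
\end{equation}
The coefficients are holomorphic in $\mathcal U$. The expansion may be differentiated, since it remains valid under continuation slightly across the legs.

Let $\Pi=\Upsilon$ outside $\mathcal U$ and $\Pi=\Upsilon\cP^{-1}$ inside. The jump $G_\Pi$, supported on $\partial\mathcal U$ and on the outer parts of the legs, is $1+\rO(t^{-5/12})$ in $L^1\cap L^\infty$. For $t\ge t_0$ the associated singular integral equation is solved by its Neumann series, uniformly in $v$ and $\sigma$. This gives
\begin{equation}\label{eq:Pi}
\Pi(z)=1+\int\frac{\rd\lambda}{2\pi\ri}\,\frac{\Pi_-(\lambda)(G_\Pi(\lambda)-1)}{\lambda-z},\qquad
\|(\Pi_--1)(G_\Pi-1)\|_{L^1}=\rO(t^{-5/6}).
\end{equation}
Undoing the transformations produces $\chi$. Since the jumps are analytic, the contours can be moved slightly. Hence $\Pi-1$ and $\Pi'$ are $\rO(t^{-5/12})$ up to the contours.

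\paragraph{The determinant.}
We use \eqref{eq:var} with $\psi=-\ri\omega^2\re^{-\kappa\omega^2}$. As $\kappa\downarrow0$ the left-hand side tends to $\partial_t\ln\det(1+V_0)$, by dominated convergence on the bent contours. Beyond the legs $\Theta_{11}=\alpha'/\alpha+(\Pi^{-1}\Pi')_{11}$. After an integration by parts the first term contributes $\int_\Gamma\psi'\cL$, which tends to $\int_\Gamma u'\cL$. For the second term we contract the contour onto $\partial\mathcal U$ and the legs. The legs contribute $\rO(\re^{-t/C})$, uniformly in $\kappa$. On the outer side of $\partial\mathcal U$ we have
\[
\Pi^{-1}\Pi'=\cP^{-1}\cP'+\cP^{-1}\Pi_{\rm in}^{-1}\Pi_{\rm in}'\cP,
\]
where $\Pi_{\rm in}$ is holomorphic in $\mathcal U$. We insert \eqref{eq:P}. Poles of order at most two do not contribute, because $\psi$ has a double zero at $\Lambda$. Up to $\rO(t^{-5/4})$, the only term of the $11$-entry with a pole of higher order is $\omega'(\Upsilon_1^2-2\Upsilon_2)_{11}/(t\omega^3)$. By \eqref{eq:model},
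\[
\partial_t\ln\det(1+V_0)=\int_\Gamma u'\cL-\frac{\tau^2(\Lambda)}{2t}+\rO(t^{-5/4}).
\]
At $t=t_0$ the determinant is non-zero and uniformly bounded. Integration gives
\begin{equation}\label{eq:det0}
\det(1+V_0)=\re^{t\int_\Gamma u'\cL}\,t^{-\tau^2(\Lambda)/2}\bigl(C_0+\rO(t^{-1/4})\bigr),
\end{equation}
where $C_0=C_0(v,\sigma)$ is bounded and non-zero.

\paragraph{The resolvent.}
Let $\cM=J_2(1+V_0)^{-1}J_1=J\cR J^\intercal$. Its kernel is \eqref{eq:green} with $z,z'\in\Gamma\pm\ri c$, where $\chi^{(1)}=\alpha\,\Pi^{(1)}$. It thus equals
\[
\alpha(z)\alpha(z')\Bigl[\frac{\Pi_{21}(z)-\Pi_{21}(z')}{z-z'}\,\Pi_{11}(z')-\frac{\Pi_{11}(z)-\Pi_{11}(z')}{z-z'}\,\Pi_{21}(z')\Bigr].
\]
The entries with an index $\infty$ arise on multiplying by $c^{-1/2}z$ or $c^{-1/2}z'$ and sending that variable to $\ri\infty$. By \eqref{eq:Pi} the difference quotients are integrals of rank-one kernels of bounded norm. Up to $\rO(t^{-5/6})$ in trace norm, only the term $(\cP_1)_{21}/(\sqrt t\,\omega)$ of the jump on $\partial\mathcal U$ contributes. Taking its residue at $\Lambda$ we obtain, in trace norm,
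\begin{equation}\label{eq:M}
\cM=t^{\tau(\Lambda)-1/2}\bigl(C_1\,\vartheta(\Lambda)\,\mathsf y\otimes\mathsf y+\rO(t^{-1/4})\bigr),\qquad
\mathsf y(z)=\frac{\alpha(z)}{z-\Lambda},\quad\mathsf y_\infty=c^{-1/2}.
\end{equation}
Here $C_1=C_1(v,\sigma)$ is bounded and non-zero, and $\|\mathsf y\|\le Cc^{-1/2}$.

\subsection{Contribution of the shifted terms}

We factor out $1+V_0$, as Its and Kozlowski \cite{IK} did for a static kernel with shifts. Define operators on $\mathfrak H$ by
\begin{align*}
N_1&=1+J_2(1+V_0)^{-1}A',\\
N_2&=1+A(1+V_0)^{-1}J_1+\bigl(A''-A(1+V_0)^{-1}A'\bigr)N_1^{-1}\cM.
\end{align*}
Both are within $C\varepsilon c^{-1/2}$ of the identity in trace norm, hence invertible. Adding first $A'J_2$ and then $J_1(A+A''J_2)$ to $V_0$, we find from the resolvent identity
\[
\det(1+V)=\det(1+V_0)\det N_1\det N_2,\qquad J_2(1+V)^{-1}J_1=N_1^{-1}\cM N_2^{-1}.
\]
Therefore
\begin{equation}\label{eq:Bfactor}
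B=\ri c\,\re^{-tu(\Lambda)}\det(1+V_0)\det N_1\det N_2\;\bigl(N_1^{-1}\cM N_2^{-1}\bigr)_{\infty\infty}.
\end{equation}

The operator $J_2$ is of trace class and independent of $t$, and the transpose of $(1+V_0)^{-1}A'$ converges strongly. So $N_1$ converges in trace norm. The same holds for $N_2$. Indeed $\|\cM\|_1\to0$, and in
\[
A(1+V_0)^{-1}J_1=(AU^{-1})\,(1+UV_0U^{-1})^{-1}\,(\vartheta_1J^\intercal)
\]
the first two factors converge strongly, while the last is of trace class and independent of $t$. The last components of $N_1^{-1}\mathsf y$ and $(N_2^\intercal)^{-1}\mathsf y$ are $c^{-1/2}(1+\rO(\varepsilon c^{-1/2}))$, so their limits are non-zero. Inserting \eqref{eq:det0} and \eqref{eq:M} into \eqref{eq:Bfactor} completes the proof of Proposition~\ref{prop:minor}.

\section{Averaging over the functional parameters}\label{sec:average}

We now prove Theorem~\ref{thm:main}. Let $\eta=1$ in case (A) and $\eta=c^{1/20}$ in case (B). For $0<r<r_0$ we put
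\begin{equation}
\delta=r^2,\qquad n_0=\delta^3\eta^2t,\qquad M=\lceil(\delta\eta^2t)^2\rceil.
\end{equation}
We first choose $r$ small, then the small parameter small, and finally let $t\to\infty$. Constants $C$ do not depend on $r$.

\subsection{Truncation of the series}

Let $W_M=\sum_{j\le M}Z^j/j!$. Let $\cG_n^M$ be $\cG_n(0,t)$ with $W$ replaced by $W_M(\sigma_\xi)$, and put
\begin{equation}
\mathsf F(v,\sigma)=W_M(\sigma)\sum_{n\le n_0}B_n(v,\sigma).
\end{equation}
The truncation costs little, and it makes $\mathsf F$ a function of small exponential type in $\sigma$.

\begin{lemma}\label{lem:trunc}
For $\|v\|<r_0$ and $t\to\infty$,
\begin{align}
\sum_{n\ge1}\cG_n(0,t)&=\sum_{n\le n_0}\cG_n^M+\rO(\re^{-\eta^2t}),\label{eq:tr1}\\
\mathsf F(v,\sigma)&=\re^{Z(\sigma)}B(v,\sigma)+\rO(\re^{-\eta^2t})&&\text{uniformly for }\|\sigma\|<r_0,\label{eq:tr2}\\
|\mathsf F(v,\sigma)|&\le2\exp\bigl\{Ct\bigl(\|v\|^2+\varepsilon+\delta\eta^2(1+\|\sigma\|)\bigr)\bigr\}&&\text{for all }\sigma\in Y.\label{eq:tr3}
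\end{align}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:int} gives $|\cG_n|\le c\,\re^{C\eta^2t}\epsilon_1^n$, where $\epsilon_1=C\varepsilon\ln(\re c/\eta)/\eta$ tends to zero with the small parameter. This bounds the terms with $n>n_0$.

Let $Z=Z(\sigma_\xi)$. For real points the quadratic part of $Z$ is non-negative, and its linear part is $\sum s_i\ln(1+\xi_i^2/c^2)$. Hence $|Z|\le Z+4\sum_k\ln\jb{\mu_k/c}$. Moving the $\lambda_j$ to the contours \eqref{eq:contours} changes $Z$ by $\rO(n)$. On these contours we thus have
\[
\re^{|Z|}\le C^n|W|\prod_k\jb{\mu_k/c}^4,\qquad|Z|\le C_2\,n\sum_i\ln\bigl(\re\jb{\xi_i/c}\bigr),
\]
the second bound being immediate from \eqref{eq:WE}. With $\kappa=1/(2C_2n)$ it follows that
\[
|W-W_M|\le(1+\kappa)^{-M}\re^{(1+\kappa)|Z|}\le\re^{-M/Cn}\,C^n|W|\prod_k\jb{\mu_k/c}^5\prod_j\jb{\lambda_j/c}^{1/2}.
\]
For $n\le n_0$ we have $M/n\ge\eta^2t/\delta$. For small $\delta$, Lemma~\ref{lem:int} now gives \eqref{eq:tr1}.

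Equation \eqref{eq:tr2} follows from Proposition~\ref{prop:minor}(i). Indeed $\varepsilon t/n_0$ tends to zero with the small parameter, and $|\re^Z-W_M|\le C\re^{-M}$ for $\|\sigma\|<r_0$. The same proposition gives \eqref{eq:tr3}, since $j!\le M^j$ for $j\le M$ implies $|W_M|\le\sum_j(M|Z|)^j/j!^2\le\re^{2\sqrt{M|Z|}}$.
\end{proof}

\subsection{The Gaussian representation}

Let $\mathsf b$ be a standard complex white noise on the two lines $\Imag\zeta=\pm2d$. We define
\[
\tilde\Xi(\lambda)=\int\frac{\mp\jb\zeta^{3/4}\,\re^{-(\lambda-\zeta)^2}}{2\pi\ri(\zeta-\lambda)}\,\mathsf b(\rd\zeta),\qquad
\Xi_1=\tilde\Xi-\tilde\Xi(0),\qquad
\Xi_2=\int\jb\zeta^{-3/4}\,\mathsf e(\zeta)\,\overline{\mathsf b(\rd\zeta)}.
\]
Then $\Ex\|\Xi_2\|^2\le Cc^{-1/4}$. For $|\Imag\lambda|\le3d/2$ the variance of $\Xi_1(\lambda)$ is $\rO(\jb\lambda^{3/2})$. The integral of $|\Xi_1|^8\jb\lambda^{-8}$ over this strip therefore has finite expectation. By the mean value property, $\Xi_1\in X$ almost surely and $\Ex\|\Xi_1\|^2\le C$. Cauchy's formula and $\mathsf e(0)=0$ give
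\begin{equation}\label{eq:cov}
\Ex[\Xi_1(\lambda)\,\Xi_2]=\mathsf e(\lambda).
\end{equation}
The law of the pair is invariant under $(\Xi_1,\Xi_2)\mapsto(\re^{\ri\phi}\Xi_1,\re^{-\ri\phi}\Xi_2)$.

On $X\times Y$ we use the norm $\|(v,\sigma)\|=\max(\|v\|/r,\|\sigma\|/r_0)$. Let $\bg=(a\,\Xi_1,\Xi_2/a)$ with $a^2=rc^{-1/8}/r_0$. Then $\Ex\|\bg\|^2\le C/(rc^{1/8})$, and Fernique's theorem \cite{Bogachev} gives
\begin{equation}\label{eq:fernique}
\Ex\,\re^{R\|\bg\|^2}\le2,\qquad R=rc^{1/8}/C.
\end{equation}
The number
\begin{equation}
\theta=(r^2+\varepsilon+\delta\eta^2)/R
\end{equation}
can be made as small as we wish. It is $\rO(r+\varepsilon/r)$ in case (A) and $\rO(c^{-1/40}/r)$ in case (B). Let $\mathsf j$ be a Lipschitz function of the norm, with values in $[0,1]$, equal to $1$ for $\|\bz\|\le1/8$ and to $0$ for $\|\bz\|\ge1/4$.

\begin{proposition}\label{prop:gauss}
As $t\to\infty$,
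\begin{equation}\label{eq:gauss}
\sum_{n\ge1}\cG_n(0,t)=\Ex\bigl[(\mathsf j\,\re^ZB)(\bg/\sqrt t)\bigr]+\rO(\re^{-\eta^2t})+\rO(\re^{-Rt/200}).
\end{equation}
\end{proposition}

\begin{proof}
For fixed $\mu$, the factor $W_M(\sigma_\xi)$ in $\cG_n^M$ grows like a power of $\ln\jb{\lambda_j}$, while $Q_\nu Q_{\nu'}=\rO(\prod\jb{\lambda_j}^{-4})$. So we may pass to the bent contours. There we write
\[
W_M(\sigma)B_n(v,\sigma)=\int\mathsf m(\rd\xi)\,\re^{t\sum_is_iv(\xi_i)}\,\phi_\xi(\sigma),\qquad
\cG_n^M=\int\mathsf m(\rd\xi)\,\phi_\xi(\sigma_\xi).
\]
The entire function $\phi_\xi$ is the product of $W_M$ and the weights. The complex measure $\mathsf m$ collects all other factors and includes the sum over $\nu,\nu'$.

Let $\phi_\xi^{(l)}$ be the homogeneous part of degree $l$ of $\phi_\xi$. Let $\mathsf F^{(l,l)}$ be the part of $\mathsf F$ of degree $l$ in both $v$ and $\sigma$. By \eqref{eq:cov} and Wick's theorem,
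\[
\Ex\Bigl[\frac1{l!}\Bigl(\sum_is_i\,\Xi_1(\xi_i)\Bigr)^l\phi_\xi^{(l)}(\Xi_2)\Bigr]=\phi_\xi^{(l)}(\sigma_\xi).
\]
For fixed $t$, Cauchy's estimate bounds $\sum_l|\phi_\xi^{(l)}(\sigma_\xi)|$ by $\exp\{\text{const}\cdot\sum_i\jb{\xi_i}^{1/8}\}$, which is integrable with respect to $|\mathsf m|$. The factors $a$ and $\sqrt t$ cancel in bidegree $(l,l)$. We obtain the exact identity
\begin{equation}\label{eq:wick}
\sum_{n\le n_0}\cG_n^M=\sum_{l\ge0}\Ex\,\mathsf F^{(l,l)}(\bg/\sqrt t).
\end{equation}

On the support of $\mathsf j$ the Taylor series of $\mathsf F$ converges uniformly. By the rotation invariance only the diagonal terms contribute to $\Ex[(\mathsf j\mathsf F)(\bg/\sqrt t)]$. The difference between \eqref{eq:wick} and this expectation is therefore $\sum_l\Ex[((1-\mathsf j)\mathsf F^{(l,l)})(\bg/\sqrt t)]$.

We apply Cauchy's estimate with the radii $r$ in $v$ and $yr_0$ in $\sigma$. By \eqref{eq:tr3},
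\[
|\mathsf F^{(l,l)}(\bz)|\le2\,\re^{C\theta Rt(1+y)}\bigl(\|\bz\|^2/y\bigr)^l
\]
for all $\bz$ and all $y>0$. The choice $y=2\|\bz\|^2$ gives
\[
\sum_l|\mathsf F^{(l,l)}(\bg/\sqrt t)|\le4\,\re^{C\theta R(t+\|\bg\|^2)}.
\]
Since $1-\mathsf j$ vanishes for $\|\bg\|^2\le t/64$, \eqref{eq:fernique} bounds the difference by $8\,\re^{C\theta Rt-Rt/128}$ if $\theta$ is small. It remains to use \eqref{eq:tr1} and \eqref{eq:tr2}.
\end{proof}

\subsection{The saddle point}

\begin{lemma}\label{lem:saddle}
There is an absolute constant $\theta_0>0$ such that the following holds. Let $\bg$ be a centred Gaussian vector in a separable complex Banach space, with $\Ex\,\re^{R\|\bg\|^2}\le2$. Let $f_t=\re^{t\cS}t^\Delta a_t$, where $\cS$, $\Delta$ and $a_t$ are holomorphic and uniformly bounded on the unit ball, $|\cS|\le\theta_0R$, and $a_t\to a_\infty$ pointwise. Then the equation
\begin{equation}\label{eq:fixed}
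\bz_*=\Ex\bigl[\cS'(\bz_*)(\bg)\;\bg\bigr]
\end{equation}
has exactly one solution with $\|\bz_*\|\le1/4$. With $\Phi=\cS(\bz_*)-\frac12\cS'(\bz_*)(\bz_*)$ we have
\[
\Ex\bigl[(\mathsf jf_t)(\bg/\sqrt t)\bigr]=\re^{t\Phi}\,t^{\Delta(\bz_*)}\Bigl(a_\infty(\bz_*)\,\Ex\,\re^{\cS''(\bz_*)(\bg,\bg)/2}+\mathrm o(1)\Bigr),
\]
and the last expectation is non-zero.
\end{lemma}

\begin{proof}
On the ball of radius $1/2$ the derivatives $\cS'$ and $\cS''$ are $\rO(\theta_0R)$, and $\Ex\|\bg\|^2\le1/R$. So \eqref{eq:fixed} is the fixed-point equation of a contraction. Let $\ell=\cS'(\bz_*)$. For $0\le s\le1$ we put
\[
I(s)=\Ex\bigl[\mathsf j(\bg/\sqrt t)\,h_s(\bg)\bigr],\qquad
h_s(\bg)=\re^{-s\sqrt t\,\ell(\bg)-s^2t\,\ell(\bz_*)/2}\,f_t(\bg/\sqrt t+s\bz_*).
\]
Let $D$ be the derivative along $\Ex[\Real\ell(\bg)\,\bg]$ plus $\ri$ times the derivative along $\Ex[\Imag\ell(\bg)\,\bg]$. Gaussian integration by parts reads $\Ex[Df]=\Ex[\ell(\bg)f]$ for bounded Lipschitz $f$. On holomorphic functions $D$ is the derivative along $\bz_*$, by \eqref{eq:fixed}. Hence $\partial_sh_s=\sqrt t\,(D-\ell(\bg))h_s$, and
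\[
I'(s)=-\sqrt t\;\Ex\bigl[h_s\,D\bigl(\mathsf j(\bg/\sqrt t)\bigr)\bigr].
\]
The integrand vanishes unless $\sqrt t/8\le\|\bg\|\le\sqrt t/4$. This event has probability at most $2\re^{-Rt/64}$, and on it $|h_s|\le t^{\rO(1)}\re^{\rO(\theta_0Rt)}$. Since $\Phi=\rO(\theta_0R)$, the difference $I(0)-I(1)$ is exponentially small compared with $\re^{t\Phi}$.

With $\bz=\bz_*+\bg/\sqrt t$ we have
\[
\re^{-t\Phi}\,t^{-\Delta(\bz_*)}I(1)=\Ex\Bigl[\mathsf j(\bg/\sqrt t)\,\re^{t(\cS(\bz)-\cS(\bz_*)-\ell(\bz-\bz_*))}\,t^{\Delta(\bz)-\Delta(\bz_*)}\,a_t(\bz)\Bigr].
\]
The $a_t$ are equicontinuous, so the integrand tends to $a_\infty(\bz_*)\re^{\cS''(\bz_*)(\bg,\bg)/2}$. It is bounded by a constant times $\exp\{\rO(\theta_0R\|\bg\|^2)+\rO(\|\bg\|)\}$, and dominated convergence applies. Finally, $\Ex\,\re^{\cS''(\bz_*)(\bg,\bg)/2}=1+\rO(\theta_0)$.
\end{proof}

On the unit ball of $X\times Y$ the function \eqref{eq:action} satisfies $|\cS|\le C\theta R$. By Proposition~\ref{prop:minor}(ii) the lemma applies to $f_t=\re^ZB$.

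\subsection{The integral equations}

It remains to identify $\bz_*=(v_*,\sigma_*)$. Because $u'(\Lambda)=0$, the variation of $\Lambda$ does not contribute to the derivatives of \eqref{eq:action}. They are
\begin{equation}
\partial_v\cS(f)=-f(\Lambda)+\int f'\cL\,\rd\lambda,\qquad
\partial_\sigma\cS(\tilde\sigma)=\int\frac{\rd\lambda}{2\pi\ri}\,u'\,\vartheta_*\,\varphi_{\tilde\sigma}.
\end{equation}
By \eqref{eq:cov}, equation \eqref{eq:fixed} becomes
\[
\sigma_*=-\mathsf e(\Lambda)+\int\mathsf e'(\mu)\cL(\mu)\,\rd\mu,\qquad v_*(\lambda)=\partial_\sigma\cS(\mathsf e(\lambda)).
\]
In view of \eqref{eq:fourier}, the first equation gives \eqref{eq:sysE} for $E=E_{\sigma_*}$. The second gives
\[
v_*'(\lambda)=\int\frac{\rd\mu}{2\pi}\,K(\lambda-\mu)\vartheta_*(\mu)u'(\mu),
\]
which together with $u'(\Lambda)=0$ is \eqref{eq:sysp} for $p=\ri u'/2$. Moreover $\cS'(\bz_*)(\bz_*)=2\,\Ex[\partial_v\cS(\Xi_1)\,\partial_\sigma\cS(\Xi_2)]=2\,\partial_v\cS(v_*)$. Hence
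\[
\Phi=\cS(\bz_*)-\partial_v\cS(v_*)=\ri\Lambda^2-2\ri\int\lambda\,\cL(\lambda)\,\rd\lambda,
\]
which is \eqref{eq:Phi} for $x=0$.

For the uniqueness write $E=S(\lambda-\Lambda)\re^{-\varphi}$ and $p=\lambda+p_1$. The system \eqref{eq:system} expresses $\varphi$, $p_1$ and $\Lambda=-p_1(\Lambda)$ as integrals against $K$. On a fixed small ball in $H^\infty(\Omega)^2\times\mathbb C$ these integrals are holomorphic in $(\varphi,p_1,\Lambda)$ and of size $\rO(\varepsilon/c)$. They therefore define a contraction of that ball. The solution found above is given by the same integrals, so it is $\rO(\varepsilon/c)$ and is the unique fixed point.

In particular $|\Phi|\le C\varepsilon$, which is much smaller than $\eta^2$ and $R$. So the error terms in \eqref{eq:gauss} are negligible. The Assumptions imply the hypothesis of Theorem~\ref{thm:series}, and we obtain \eqref{eq:main} with
\begin{equation}\label{eq:amplitude}
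\mathcal A=\frac{\re^{Z(\sigma_*)}\,\mathcal B(v_*,\sigma_*)\;\Ex\,\re^{\cS''(\bz_*)(\bg,\bg)/2}}{\det_\R(1-K\vartheta/2\pi)},
\end{equation}
in the units fixed at the beginning of Section~\ref{sec:minor}. This constant is non-zero if $\vartheta(\Lambda)\neq0$. Theorem~\ref{thm:main} is proved.

\section{Discussion}\label{sec:discussion}

We have obtained the exponential rate and the power of $t$ in the dynamical field correlation function of the Lieb--Liniger gas at finite coupling. The proof gives a precise meaning to the averaging over dual fields in \cite{KKS,S99}. The field that dresses the dispersion relation takes values of order $t$. This is why the Fredholm minor has to be controlled uniformly for complex phase functions, and why the saddle point leaves the real axis.

Theorem~\ref{thm:main} does not cover the whole phase diagram. At strong coupling and positive chemical potential the functions $D_\pm$ have zeros close to the real axis. These correspond to the poles treated in \cite{GKM}. We expect that each term of the resulting expansion has its own saddle point in $X\times Y$, and hence its own rate, but we have not proved this. If the gas is neither dilute nor strongly coupled, Lemma~\ref{lem:int} no longer gives the convergence of the series. Finally, we have shown that the amplitude exists and does not vanish, but we have not reduced \eqref{eq:amplitude} to a closed form.

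\appendix
\section{The grand canonical ensemble}\label{app:gibbs}

The grand canonical correlation function is the average of $\cG_\mu$ with weights proportional to $\exp\{(hN-\sum\mu_k^2)/T\}$. Under this law $L^{-1}\sum_k\delta_{\mu_k}$ converges weakly, in probability, to the density $\rho$ that belongs to \eqref{eq:YY}. This is the law of large numbers that results from the large deviation analysis of Dorlas, Lewis and Pul\'e \cite{DLP} and the uniqueness of the solution of the Yang--Yang variational problem \cite{YY}. Since the pressure is finite for every $h$, the moments of $N/L$ are bounded. We still need the second condition in \eqref{eq:represent}.

The Bethe states with $N$ roots are labelled by the $N$-element subsets $\{k_j\}$ of the lattice $\frac{2\pi}L(\mathbb Z+\frac{N+1}2)$, through
\[
k_j=\mu_j+\frac2L\sum_l\arctan\frac{\mu_j-\mu_l}c.
\]
This relation defines $\mu$ for all $k\in\R^N$, and $|\mu_j-k_j|\le\pi N/L$. Its Jacobian matrix is $1+\mathsf L$, where $\mathsf L$ is the graph Laplacian with weights $K(\mu_j-\mu_l)/L$. The matrix $(1+\mathsf L)^{-1}$ is symmetric and stochastic, and $|(\mathsf L\mu)_j|\le N/L$ because $|\lambda K(\lambda)|\le1$. Hence
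\[
\frac{\partial}{\partial k_j}\sum_l\mu_l^2=2\bigl((1+\mathsf L)^{-1}\mu\bigr)_j=2k_j+\rO(N/L).
\]

Fix $D$ and consider the states with $N\le DL$. For large $L$ each of them has at least $L$ vacant sites $k'$ with $|k'|\le\pi(D+2)$, out of $\rO(L)$ sites in this range. Moving a particle from $k$ to such a site lowers the energy by at least $k^2-C_D\jb k$. For fixed $k$ and $k'$ this move is injective. Summing over $k'$ shows that the probability that $N\le DL$ and $k$ is occupied is at most $C_D\,\re^{-(k^2-C_D\jb k)/T}$. Consequently
\[
\sup_L\ \Ex\Bigl[\mathbf 1_{N\le DL}\,\frac1L\sum_j\re^{\mu_j^2/2T}\Bigr]<\infty.
\]

For every $\epsilon>0$ we can thus choose, for each large $L$, a set of states of probability at least $1-\epsilon$, such that every sequence drawn from these sets represents $\vartheta$. By Section~\ref{sec:series}, $\cG_\mu(x,t)\to\cG(x,t)$ uniformly on these sets. The remaining states contribute $\rO(\sqrt\epsilon)$, since $|\cG_\mu|\le N/L$. This proves the last statement of Theorem~\ref{thm:series}.

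\begin{thebibliography}{99}
\small
\bibitem{Bogachev} V.~I. Bogachev, \emph{Gaussian Measures}, Amer. Math. Soc., 1998.
\bibitem{Calderon} A.~P. Calder\'on, Cauchy integrals on Lipschitz curves and related operators, Proc. Natl. Acad. Sci. USA 74 (1977), 1324.
\bibitem{DZ} P. Deift and X. Zhou, A steepest descent method for oscillatory Riemann--Hilbert problems, Ann. of Math. 137 (1993), 295.
\bibitem{Dorlas} T.~C. Dorlas, Orthogonality and completeness of the Bethe Ansatz eigenstates of the nonlinear Schroedinger model, Commun. Math. Phys. 154 (1993), 347.
\bibitem{DLP} T.~C. Dorlas, J.~T. Lewis and J.~V. Pul\'e, The Yang--Yang thermodynamic formalism and large deviations, Commun. Math. Phys. 124 (1989), 365.
\bibitem{GKM} F. G\"ohmann, K.~K. Kozlowski and M.~D. Minin, Asymptotic analysis of a Fredholm determinant occurring in the description of the dynamical correlation functions of the Lieb--Liniger Bose gas, arXiv:2608.16727.
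\bibitem{GKMW} F. G\"ohmann, K.~K. Kozlowski, M.~D. Minin and A. Wei{\ss}e, Asymptotic analysis of the dynamical field-field correlation function of the impenetrable Bose gas, arXiv:2611.08350.
\bibitem{Granet} E. Granet, Low-density limit of dynamical correlations in the Lieb--Liniger model, arXiv:2010.11184.
\bibitem{Its} A.~R. Its, Asymptotics of solutions of the nonlinear Schr\"odinger equation and isomonodromic deformations of systems of linear differential equations, Soviet Math. Dokl. 24 (1981), 452.
\bibitem{IIKS} A.~R. Its, A.~G. Izergin, V.~E. Korepin and N.~A. Slavnov, Differential equations for quantum correlation functions, Int. J. Mod. Phys. B 4 (1990), 1003.
\bibitem{IIKV} A.~R. Its, A.~G. Izergin, V.~E. Korepin and G.~G. Varzugin, Large time and distance asymptotics of field correlation function of impenetrable bosons at finite temperature, Physica D 54 (1992), 351.
\bibitem{IK} A.~R. Its and K.~K. Kozlowski, On determinants of integrable operators with shifts, arXiv:1301.2221.
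\bibitem{IS} A.~R. Its and N.~A. Slavnov, On the Riemann--Hilbert approach to asymptotic analysis of the correlation functions of the quantum nonlinear Schr\"odinger equation: interacting fermion case, Theor. Math. Phys. 119 (1999), 541.
\bibitem{KKS} T. Kojima, V.~E. Korepin and N.~A. Slavnov, Determinant representation for dynamical correlation functions of the quantum nonlinear Schr\"odinger equation, Commun. Math. Phys. 188 (1997), 657.
\bibitem{K82} V.~E. Korepin, Calculation of norms of Bethe wave functions, Commun. Math. Phys. 86 (1982), 391.
\bibitem{K15} K.~K. Kozlowski, Large-distance and long-time asymptotic behavior of the reduced density matrix in the non-linear Schr\"odinger model, Ann. Henri Poincar\'e 16 (2015), 437.
\bibitem{KMS} K.~K. Kozlowski, J.~M. Maillet and N.~A. Slavnov, Long-distance behavior of temperature correlation functions in the one-dimensional Bose gas, arXiv:1011.3149.
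\bibitem{LL} E.~H. Lieb and W. Liniger, Exact analysis of an interacting Bose gas. I, Phys. Rev. 130 (1963), 1605.
\bibitem{Onsager} L. Onsager, Electrostatic interaction of molecules, J. Phys. Chem. 43 (1939), 189.
\bibitem{PK} O.~I. P\^a\c{t}u and A. Kl\"umper, Correlation lengths of the repulsive one-dimensional Bose gas, arXiv:1211.4200.
\bibitem{SE} R. Senese and F.~H.~L. Essler, Finite temperature single-particle Green's function in the Lieb--Liniger model, arXiv:2508.17908.
\bibitem{S89} N.~A. Slavnov, Calculation of scalar products of wave functions and form factors in the framework of the algebraic Bethe Ansatz, Theor. Math. Phys. 79 (1989), 502.
\bibitem{S99} N.~A. Slavnov, Integral equations for correlation functions of a quantum one-dimensional Bose gas, Theor. Math. Phys. 121 (1999), 1358.
\bibitem{YY} C.~N. Yang and C.~P. Yang, Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction, J. Math. Phys. 10 (1969), 1115.
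\end{thebibliography}

\end{document}
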